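\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Off}{\operatorname{Off}}

\title{Pin-wheel staircases in del Pezzo surfaces}
\author{Claude}
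\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the packing problem for rational homology ellipsoids in any rational
symplectic surface, as long as their total perimeter is at most the
anticanonical area. Apart from volume, the obstructions are the solutions of a
Diophantine system which generalises the Markov equation. We deduce that every
Lagrangian pin-wheel of order $p$ in a monotone del Pezzo surface of degree $d$,
with $dp^2\geq5$, has an infinite periodic staircase, and we give a formula for
it. The same holds for log del Pezzo surfaces with one cyclic quotient
singularity, and the accumulation points of these staircases generate all real
quadratic fields. No classification of pin-wheels is used. In the projective
plane, the argument gives a new proof that $p$ is a Markov number.
\end{abstract}

\tableofcontents

\section{Introduction}

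\subsection{New targets for pin-ellipsoids}

Suppose that a closed symplectic 4-manifold $(X,\omega)$ contains a Lagrangian
pin-wheel, for instance an $\RP^2$ or the vanishing cycle of a Wahl
singularity. A small neighbourhood of the pin-wheel is a \emph{pin-ellipsoid}
$E_{p,q}(\alpha,\beta)$, and we want to know how large this neighbourhood can be
made.
\begin{itemize}
\item[(Q1)] {\bf Embedding problem.} For which $\alpha,\beta$ does the small
neighbourhood extend to an embedding of $E_{p,q}(\alpha,\beta)$?
\item[(Q2)] {\bf Packing problem.} To which sizes can the neighbourhoods of
several disjoint pin-wheels be grown while remaining disjoint?
\end{itemize}

For $p=1$ the pin-wheel is a point and the domains are ordinary ellipsoids.
McDuff and Schlenk \cite{McDSch} found that the answer to (Q1) in $\CP^2$ is an
infinite staircase. Such staircases also occur in the monotone del Pezzo
surfaces of degree at least $5$; see \cite{CGHMP,CV,McDSie}. Adaloglou, Brendel,
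Evans, Hauber and Schlenk \cite{ABEHS} introduced pin-ellipsoids and found an
infinite staircase for each pin-wheel in $\CP^2$. They also solved (Q2) for two
and three pin-balls belonging to a Markov triple. Their staircase proof rests
on a classification: any pin-wheel in $\CP^2$ can be moved to a standard
position in an almost toric fibration, where the embeddings and the obstructions
can be seen. Adaloglou and Hauber \cite{AH} have since found related staircases
for equivariant embeddings.

Del Pezzo surfaces of every degree contain many pin-wheels, coming from the
degenerations in \cite{HP}. We show that the staircase phenomenon holds for all
pin-wheels in all of these surfaces, with at most one exception: $\RP^2$ in
degree one. We never put a pin-wheel in standard position. Instead,
Theorem~\ref{thm:packing} answers (Q2) in homological terms, in a natural range
of sizes and for every rational surface. Theorem~\ref{thm:stairs} extracts the
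staircases from this answer. The proofs apply equally to cyclic orbifold points,
so we treat both cases together.

\subsection{Pin-ellipsoids, orbi-ellipsoids and germs}

Fix coprime integers $0\leq a<n$, and let $\Pi\subset\RR^2$ be the cone spanned
by
\[
w_1=(n,a),\qquad w_2=(0,1).
\]
A \emph{model of type $(n,a)$} is one of the following spaces $U$:
\begin{itemize}
\item the toric orbifold $\CC^2/\ZZ_n$ with moment image $\Pi$;
\item if $(n,a)=(p^2,pq-1)$, the rational homology ball $B_{p,q}$, which is almost
toric over $\Pi$ with one node on the ray spanned by $(p,q)$.
\end{itemize}
In the first case let $Z$ be the origin. In the second case, $U$ is toric
outside a compact set. The radial Liouville field of the toric part extends over
$U$, because $U$ is a rational homology ball whose end is a lens space, and we let
$Z$ be the skeleton of an extension. In both cases, the Liouville flow makes
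$U\setminus Z$ a toric manifold with moment map
$\mu\colon U\setminus Z\to\Pi\setminus\{0\}$.

\begin{definition}
The \emph{ellipsoid} $E(\alpha,\beta)\subset U$ is the union of $Z$ and the
$\mu$-preimage of the triangle with vertices $0$, $\alpha w_1$, $\beta w_2$. Its
volume is $n\alpha\beta/2$, and we call $\alpha+\beta$ its \emph{perimeter}.
\end{definition}

For $U=B_{p,q}$ this is the pin-ellipsoid $E_{p,q}(\alpha,\beta)$ of
\cite{ABEHS}: the definitions agree for large $\alpha,\beta$, and hence up to
symplectomorphism for all $\alpha,\beta$ by scaling. For $U=\CC^2/\ZZ_n$ it is the
quotient of a standard ellipsoid with capacities $n\alpha$ and $n\beta$.
Embeddings of ellipsoids are understood to be defined on a neighbourhood.

\begin{definition}
A \emph{germ} in $X$ is a symplectic embedding of some $E(\epsilon,\epsilon)$
into $X$. An embedding of $E(\alpha,\beta)$ \emph{extends} the germ if the two
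maps agree on $E(\delta,\delta)$ for some $\delta>0$.
\end{definition}

Each Lagrangian $(p,q)$-pin-wheel gives a germ, by Khodorovskiy's neighbourhood
theorem \cite[Lemma 3.4]{Kho}. So does each smooth point or cyclic orbifold
point, by Darboux's theorem.

\begin{notation}\label{not:standing}
Throughout, $(X,\omega)$ is a closed connected symplectic 4-manifold, or a
4-orbifold with isolated cyclic singularities, such that
\[
b_1(X)=0,\qquad b^+(X)=1,\qquad c_1\cdot\omega>0.
\]
Here $c_1=c_1(X)$, we write $\omega$ also for its cohomology class, and we
identify homology with cohomology by Poincar\'e duality. The main examples are
rational surfaces and log del Pezzo surfaces. We fix disjoint germs
$\iota_1,\dots,\iota_\nu$ of types $(n_j,a_j)$, whose images contain all singular
points of $X$. Let $V$ be the complement of their interiors.
\end{notation}

\subsection{The Markov system}

The boundary of $V$ is a union of lens spaces, and
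$H_2(V,\partial V;\QQ)=H_2(X;\QQ)$. Thus a class $R\in H_2(V,\partial V;\ZZ)$ has
a rational square $R^2$, a Chern number $c_1\cdot R$ and an area $\omega\cdot R$.
It also has a boundary $\partial_jR\in\ZZ_{n_j}$ in the first homology of the
$j$th lens space. The generator of this group is specified in
Section~\ref{ss:lattice}.

\begin{definition}\label{def:solution}
A \emph{solution of the Markov system} consists of a class
$R\in H_2(V,\partial V;\ZZ)$ with $\omega\cdot R>0$, and integer pairs
$(x_j,y_j)$ for $j=1,\dots,\nu$, each of which is zero or has two positive
entries. If $k$ is the number of non-zero pairs, we require
\begin{gather}
y_j\equiv\partial_jR,\qquad x_j\equiv a_jy_j\pmod{n_j},\label{eq:cong}\\
R^2=\sum_j\frac{x_jy_j}{n_j}-1,\qquad
c_1\cdot R=\sum_j\frac{x_j+y_j}{n_j}+1-k.\label{eq:system}
\end{gather}
\end{definition}

To explain the name, take a single $(p,q)$-pin-wheel in a manifold $X$, and
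$k=1$. Since $H_1(B_{p,q};\ZZ)=\ZZ_p$, the class $A=pR$ lies in $H_2(X;\ZZ)$.
Equations \eqref{eq:system} become
\begin{equation}\label{eq:pin}
xy=A^2+p^2,\qquad x+y=p\,c_1\cdot A.
\end{equation}
For $X=\CP^2$ and $A$ of degree $m$, eliminating $x$ gives Markov's equation
$p^2+m^2+y^2=3pmy$.

\subsection{The packing problem}

\begin{theorem}[Packing Theorem]\label{thm:packing}
Let $X$ and $\iota_1,\dots,\iota_\nu$ be as in Notation~\ref{not:standing}, and
let $\alpha_j,\beta_j>0$ satisfy
\begin{equation}\label{eq:perimeter}
\sum_j(\alpha_j+\beta_j)\leq c_1\cdot\omega.
\end{equation}
The following are equivalent.
\begin{itemize}
\item[\rm(i)] For every $t\in(0,1)$, the germs extend to disjoint symplectic
embeddings of the ellipsoids $E(t\alpha_j,t\beta_j)$.
\item[\rm(ii)] We have $\sum_jn_j\alpha_j\beta_j\leq\omega^2$, and every solution
of the Markov system satisfies
\begin{equation}\label{eq:ineq}
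\sum_j\min\{\alpha_jx_j,\beta_jy_j\}\leq\omega\cdot R.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remarks}
\begin{itemize}
\item[(a)] The theorem allows any number of pin-wheels, any number of blow-ups in
$X$, and irrational or non-monotone symplectic classes. The implication from (i)
to (ii) holds without \eqref{eq:perimeter}.
\item[(b)] The sphere behind the Two Pin-Ball Theorem of \cite{ABEHS} gives a
solution with $k=2$. For one ordinary ellipsoid, solutions are the numerical data
of rational curves with an $(x,y)$-cusp. The use of such curves as obstructions
is due to McDuff and Siegel \cite{McDSie}.
\end{itemize}
\end{remarks}

\subsection{The embedding problem}

\begin{notation}\label{not:mono}
Suppose now that $X$ is monotone, normalised by $\omega=c_1$, and that there is a
single germ, of type $(n,a)$. Let $\cA\subset\RR^2_{>0}$ be the set of
$(\alpha,\beta)$ for which it extends to $E(\alpha,\beta)$. Put
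\[
d=c_1^2,\qquad N=nd.
\]
We will see that $N$ is an integer; for a pin-wheel, $N=dp^2$. Assume $N\geq5$
and define $\tau>1$, $\sigma$ and $\phi$ by
\[
\tau+\frac1\tau=N-2,\qquad \sigma=\frac{1+\tau}{n},\qquad \phi(r)=N-2-\frac1r.
\]
Let $\cR$ be the set of those ratios $x/y$ of solutions with $k=1$ which lie in
$(1/\tau,\tau)$.
\end{notation}

\begin{theorem}[Staircase Theorem]\label{thm:stairs}
In the situation of Notation~\ref{not:mono}, the following hold.
\begin{itemize}
\item[\rm(a)] The set $\cR$ is a strictly increasing sequence $(r_i)_{i\in\ZZ}$
with limits $1/\tau$ and $\tau$. It is periodic: there is an $h\geq1$ with
$r_{i+h}=\phi(r_i)$ for all $i$.
\item[\rm(b)] Inside the square $(0,\sigma)^2$, the set $\cA$ is the infinite
staircase
\[
\cA\cap(0,\sigma)^2=\bigcup_{i\in\ZZ}
\left(0,\frac{1+r_i^{-1}}{n}\right)\times\left(0,\frac{1+r_{i+1}}{n}\right).
\]
\item[\rm(c)] If $\tau\leq\max\{\alpha/\beta,\beta/\alpha\}\leq N-2$, then
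$(\alpha,\beta)\in\cA$ if and only if $\alpha+\beta<d$.
\end{itemize}
\end{theorem}

\begin{remarks}\label{rmk:stairs}
\begin{itemize}
\item[(a)] For aspect ratios in $(1/\tau,\tau)$, the volume constraint
$n\alpha\beta<d$ forces $\alpha,\beta<\sigma$. So the theorem determines $\cA$ for
all aspect ratios between $1/(N-2)$ and $N-2$. The steps accumulate at
$(\sigma,d-\sigma)$ and $(d-\sigma,\sigma)$, where the line $\alpha+\beta=d$ meets
the volume curve. For ordinary ellipsoids this is the accumulation point of
\cite{CGHMP}; see \cite{Mag} for a study of full fillings at that point.
\item[(b)] Only finitely many ratios need to be tested to compute a staircase.
Indeed, every solution satisfies
\begin{equation}\label{eq:hodge}
Nxy-(x+y)^2\leq nN
\end{equation}
(Lemma~\ref{lma:discrete}), which bounds $x$ and $y$ within one period. In
particular, the pin-wheels of a given type in a given surface have only finitely
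many different staircases. Their union, which describes all embeddings of
$E_{p,q}(\alpha,\beta)$ with $\alpha,\beta<\sigma$, is again an infinite
staircase.
\item[(c)] Several problems are left open. We do not determine $\cA$ for aspect
ratios beyond $N-2$, and we do not classify embeddings up to isotopy. Nor do we
decide whether there are staircases when $N\leq4$. For pin-wheels with $p\geq2$,
the only such case is $(d,p)=(1,2)$.
\end{itemize}
\end{remarks}

\begin{example}[The cubic surface]
The real locus of the Fermat cubic is an $\RP^2$. For any Lagrangian $\RP^2$ in
the monotone cubic surface, $(n,a)=(4,1)$ and $N=12$, and $[1,9)$ is a
fundamental domain for $\phi$. On this interval $12r-(1+r)^2\geq8$, so
\eqref{eq:hodge} gives $y\leq2$. The only pairs with $x\equiv y\bmod4$ which
remain are $(1,1)$, $(2,2)$ and $(5,1)$. Both ratios $1$ and $5$ must occur, since
otherwise the box with corner $(\frac32,\frac32)$ or $(\frac12,\frac52)$ would
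violate the volume constraint. Hence
\[
\cR=\left\{\dots,\tfrac19,\tfrac15,1,5,9,\tfrac{49}5,\dots\right\}.
\]
The outer corners are $(\frac12,\frac32)$, $(\frac3{10},\frac52)$,
$(\frac5{18},\frac{27}{10}),\dots$ and their mirror images, and
$\sigma=\frac12(3+\sqrt6)$.
\end{example}

\begin{example}[Degree one]
For a $(3,1)$-pin-wheel in degree one, $(n,a)=(9,2)$ and $N=9$. In the
fundamental domain $[\frac12,5)$, the pairs allowed by \eqref{eq:cong} and
\eqref{eq:hodge} are $(3,6)$, $(2,1)$, $(4,2)$ and $(6,3)$. Again volume forces
both ratios to occur. So
$\cR=\{\dots,\frac15,\frac12,2,5,\frac{13}2,\dots\}$, and we obtain a rescaled copy
of the Fibonacci staircase.
\end{example}

The fact that $\cR$ is non-empty restricts which pin-wheels can exist.

\begin{corollary}\label{cor:markov}
If a monotone del Pezzo surface $X$ of degree $d$ contains a Lagrangian
$(p,q)$-pin-wheel with $dp^2\geq5$, then \eqref{eq:pin} has infinitely many
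solutions with $A\in H_2(X;\ZZ)$, $x,y>0$ and $c_1\cdot A\equiv qy\bmod p$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:stairs}(a). The congruence $x\equiv(pq-1)y\bmod p^2$ says
that $p\,c_1\cdot A\equiv pqy\bmod p^2$.
\end{proof}

For $\CP^2$ we conclude that $p$ belongs to a Markov triple $(p,m,y)$ with
$q\equiv3my^{-1}\bmod p$. This is the constraint found by Evans and Smith
\cite{ES}. These triples form the sequence $(p,m_i,m_{i+1})$ of \cite{ABEHS}, so
the possible ratios are $m_{i-1}/m_{i+1}$. Volume forces all of them to occur, and
Theorem~\ref{thm:stairs}(b) becomes the Staircase Theorem of \cite{ABEHS}, with
lines of area $3$.

\begin{corollary}
Every integer $N\geq5$ occurs in Theorem~\ref{thm:stairs}. Every real quadratic
field is generated by the accumulation point of an infinite staircase.
\end{corollary}

\begin{proof}
The blow-up of $\PP(1,1,n)$ at $n+3$ general points is a log del Pezzo surface
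\cite{CavP}. It has a single point of type $\frac1n(1,1)$ and degree
$(n+2)^2/n-(n+3)$, so $N=n+4$. Every real quadratic field contains a unit
$\tau>1$ of norm one, and $\tau+1/\tau$ is an integer which is at least $3$.
\end{proof}

\subsection{Idea of proof for Theorems \ref{thm:packing} and \ref{thm:stairs}}

As in \cite{McD09,ABEHS}, we replace each ellipsoid by a chain $C$ of symplectic
spheres in a closed manifold $Y$. The sizes of the ellipsoids are recorded by a
class $W\in H^2(Y;\RR)$. By inflation, the ellipsoids embed if $W$ has positive
square and is non-negative on the chains and on all exceptional spheres.

The exceptional spheres which meet each chain at most once give solutions of the
Markov system. The point is that the others can be ignored. If $S$ meets a chain
$C$ twice, then $S\cup C$ contains a cycle, so the adjoint class $K_Y+S+C$ is
represented by holomorphic curves. (This device is familiar from the theory of
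open algebraic surfaces \cite{Miy}.) By induction on area, $W\cdot S$ is at least
$W\cdot(-K_Y-C)$, and this is non-negative by \eqref{eq:perimeter}.

For the Staircase Theorem we need to know that solutions exist. If there were
too few, a whole arc of ellipsoids would fill $X$. We show that a rational
full filling obeys an exact equation, which has only finitely many solutions
on the arc. Periodicity comes from a symmetry of the Markov system. It is a
numerical version of the twist of Orevkov \cite{Ore}, which was generalised to del
Pezzo surfaces in \cite{McDSie}.

\subsection{Outline of the paper}

Section~\ref{sec:notation} sets up the toric notation.
Section~\ref{sec:blowup} computes the homology of the blow-up and explains how to
blow down in families. Section~\ref{sec:curves} collects what we need about
holomorphic curves and inflation. Section~\ref{sec:proofs} proves the two main
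theorems.

\section{Notation and definitions}\label{sec:notation}

\subsection{Subdivisions}\label{ss:lattice}

Fix a model of type $(n,a)$. We describe an integral linear function $\rho$ on
$\RR^2$ by its values $x=\rho(w_1)$ and $y=\rho(w_2)$. This identifies the lattice
of such functions, which is the lattice of circle subgroups of the torus, with
\[
\Lambda=\{(x,y)\in\ZZ^2\,:\,x\equiv ay\bmod n\}.
\]
Primitivity always refers to $\Lambda$. The inward normals of $\Pi$ are $(n,0)$
and $(0,n)$. So the first homology of the boundary of an ellipsoid is
$\Lambda/n\ZZ^2$, which we identify with $\ZZ_n$ by $(x,y)\mapsto y$. We use this to
define $\partial_j$, with the overall sign which makes
Lemma~\ref{lma:homology}(b) true.

\begin{definition}
A \emph{subdivision} is a sequence of vectors $\rho_i=(x_i,y_i)\in\Lambda$ with
non-negative entries, $0\leq i\leq m+1$ and $m\geq1$, such that
\[
\rho_0=(n,0),\qquad\rho_{m+1}=(0,n),\qquad x_iy_{i+1}-x_{i+1}y_i=n.
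\]
\end{definition}

Consecutive vectors form a basis of $\Lambda$, so
$\rho_{i-1}+\rho_{i+1}=b_i\rho_i$ for integers $b_i$. Note that $y_1=x_m=1$. Any
finite set of primitive vectors with positive entries is part of a subdivision.

\subsection{Pavilions and offcuts}

We borrow the terminology of \cite{ABEHS}. For
$\lambda=(\lambda_1,\dots,\lambda_m)\in\RR^m$, put $\lambda_0=\lambda_{m+1}=0$ and
\[
\ell_i(\lambda)=b_i\lambda_i-\lambda_{i-1}-\lambda_{i+1}\qquad(1\leq i\leq m).
\]
Call $\lambda$ \emph{Delzant} if all $\ell_i(\lambda)$ are positive. In that case
the \emph{pavilion} $\{z\in\Pi:\rho_i(z)\geq\lambda_i\text{ for all }i\}$ is a
Delzant polygon, whose compact edges have affine lengths $\ell_i(\lambda)$. Over
these edges lies a chain of symplectic spheres $C_1,\dots,C_m$ with $C_i^2=-b_i$,
meeting orthogonally. The \emph{offcut} is
\[
\Off(\lambda)=Z\cup\mu^{-1}\{z:\rho_i(z)\leq\lambda_i\text{ for some }
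1\leq i\leq m\}\subset U.
\]

To an ellipsoid we associate the vector
\[
\lambda^{\alpha,\beta}_i=\min\{\alpha x_i,\beta y_i\}.
\]
By concavity of the minimum, $\ell_i(\lambda^{\alpha,\beta})\geq0$. Comparing the
vertices of the triangles shows:
\begin{itemize}
\item if $\lambda_i\leq\lambda_i^{\alpha,\beta}$ for all $i$, then
$\Off(\lambda)\subset E(\alpha,\beta)$;
\item if $\alpha x_e=\beta y_e$ and $\lambda_e\geq\lambda_e^{\alpha,\beta}$ for
some index $e$, then $\Off(\lambda)\supset E(\alpha,\beta)$.
\end{itemize}
If $\alpha/\beta$ is rational, there is a unique primitive vector with positive
entries and $\alpha x=\beta y$. We call it the \emph{girdle vector}.

\section{Geometry and topology of pavilion blow-ups}\label{sec:blowup}

Choose a subdivision and a Delzant vector for each germ. Suppose that the germs
extend to disjoint embeddings of the offcuts; this is automatic when the vectors
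are small. The \emph{pavilion blow-up} $(Y,\Omega_\lambda)$ is the closed symplectic
manifold obtained by removing the offcuts and collapsing the resulting boundaries
to chains, as in the toric model.

Replacing $\lambda$ by $u\lambda$, for $u\in(0,1]$, gives a deformation of
symplectic manifolds. For small $u$ the blow-up depends only on the germs. We use
this deformation to identify all blow-ups with the same subdivisions with one
manifold $Y$, and we identify $V$ with the complement of a neighbourhood of the
chains. We write $c=c_1(Y)$. Unless a chain has been specified, sums over $i$
run over the spheres of all chains.

\subsection{Homology}

For a sphere $C_i$ in a chain of type $(n,a)$, define
\[
g_i=\frac{x_i+y_i}{n},\qquad
C_i^*=-\frac1n\sum_{l=1}^m\min\{x_iy_l,x_ly_i\}\,C_l,
\]
where the sum is over the same chain. For any $\lambda$, put
\[
W_\lambda=\omega-\sum_i\lambda_iC_i,\qquad\Delta=c-\sum_iC_i.
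\]

\begin{lemma}\label{lma:homology}
\begin{itemize}
\item[\rm(a)] There is an orthogonal splitting
$H_2(Y;\QQ)=H_2(X;\QQ)\oplus\langle C_i\rangle$, and $b_1(Y)=0$, $b^+(Y)=1$.
Moreover $C_i^*\cdot C_l=\delta_{il}$ and $(C_i^*)^2=-x_iy_i/n$.
\item[\rm(b)] Given $R\in H_2(V,\partial V;\ZZ)$ and integers $s_i$, there is a
class $S\in H_2(Y;\ZZ)$ which restricts to $R$ and has $S\cdot C_i=s_i$ if and only
if, for each $j$, $\partial_jR=\sum s_iy_i$, summed over the $j$th chain.
Rationally, $S=R+\sum_is_iC_i^*$.
\item[\rm(c)] We have $[\Omega_\lambda]=W_\lambda$ and
$c=c_1+\sum_i(1-g_i)C_i$.
\item[\rm(d)] With sums taken over the chains,
\[
W_\lambda\cdot\Delta=c_1\cdot\omega-\sum(\lambda_1+\lambda_m),\qquad
\Delta^2=c_1^2-\sum(g_1+g_m).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The splitting and the Betti numbers follow from Mayer--Vietoris. Indeed, the
ellipsoids are rationally acyclic, their boundaries are lens spaces, and the
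chains are negative definite, being exceptional divisors of resolutions.

For any vector $f$, we have $(\sum_lf_lC_l)\cdot C_i=-\ell_i(f)$. The function
$f_l=\min\{x_iy_l,x_ly_i\}/n$ vanishes at $l=0,m+1$. It equals $x_iy_l/n$ for
$l\leq i$ and $x_ly_i/n$ for $l\geq i$. Hence $\ell_l(f)=0$ for $l\neq i$, while
$\ell_i(f)=(x_iy_{i+1}-x_{i+1}y_i)/n=1$. This proves the claims about $C_i^*$.

(b) The second homology of a neighbourhood of the chains, relative to its
boundary, is freely generated by normal discs to the $C_i$. The boundary of the
$i$th disc is an orbit of the circle $\rho_i$. Two relative classes glue exactly
when their boundaries match.

(c) Both sides of each equation agree on $V$, so it suffices to evaluate on $C_i$.
We have $W_\lambda\cdot C_i=\ell_i(\lambda)$, which is the area of $C_i$. Since
$g_i$ is linear in $\rho_i$ and $g_0=g_{m+1}=1$, we have
$-\ell_i(1-g)=2-b_i=c\cdot C_i$.

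(d) By (c), $\Delta=c_1-\sum_ig_iC_i$. By adjunction, $\Delta\cdot C_i$ is $2$ minus
the number of neighbours of $C_i$. So $\Delta\cdot\sum_if_iC_i=\sum(f_1+f_m)$ for
any $f$, and both formulas follow.
\end{proof}

In particular, the entries of a Delzant vector are positive, and Delzant vectors
exist, since the $\ell_i(\lambda)$ can be prescribed freely.

\begin{lemma}\label{lma:girdle}
Suppose that the $j$th subdivision contains the girdle vector of
$E(\alpha_j,\beta_j)$ for each $j$. Let $W$ be the class associated with the vectors
$\lambda^{\alpha_j,\beta_j}$. Then
\[
W^2=\omega^2-\sum_jn_j\alpha_j\beta_j,\qquad
W\cdot\Delta=c_1\cdot\omega-\sum_j(\alpha_j+\beta_j).
\]
In the $j$th chain, $W$ vanishes on every sphere except the sphere $C_e$ of the
girdle vector, and $W\cdot C_e=n_j\alpha_j/y_e$.
\end{lemma}

\begin{proof}
In each chain $\alpha x_e=\beta y_e$, so
$-\sum_i\lambda_i^{\alpha,\beta}C_i=(n\alpha/y_e)\,C_e^*$. This class has square
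$-n\alpha\beta$. Also $\lambda^{\alpha,\beta}_1=\beta$ and
$\lambda^{\alpha,\beta}_m=\alpha$, since $y_1=x_m=1$ and the ratios $x_i/y_i$
decrease. Now apply Lemma~\ref{lma:homology}.
\end{proof}

\subsection{Blowing down}

The following is the standard way to turn a deformation of the blow-up into an
embedding; compare \cite{McD09}.

\begin{lemma}\label{lma:blowdown}
Let $\Omega_s$, $s\in[0,1]$, be a smooth family of symplectic forms on $Y$, starting
at a small pavilion blow-up of the germs. Suppose that the chains are symplectic
with orthogonal intersections for all $s$, and that
$[\Omega_s]=W_{\lambda(s)}$. Then the germs extend to disjoint embeddings of the
offcuts determined by $\lambda(1)$.
\end{lemma}

\begin{proof}
The spheres have areas $\ell_i(\lambda(s))$, so $\lambda(s)$ is Delzant. A
neighbourhood of an orthogonal chain is determined by its areas and
self-intersections \cite{Sym}. The proof is a Moser argument and works with
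parameters. So we can identify neighbourhoods of the chains in $(Y,\Omega_s)$ with
their toric models, smoothly in $s$ and starting with the given identification.

Remove the chains and glue in the offcuts for $\lambda(s)$. This gives a smooth
family $(X_s,\omega_s)$ with $X_0=X$. For some $\delta>0$, all of the offcuts contain
$E(\delta,\delta)$. Trivialise the family so that these small ellipsoids are fixed.
The class of $\omega_s$ is determined by its restriction to $V$, so it is constant.
The form $\dot\omega_s$ vanishes on the small ellipsoids, which have trivial
$H^1(\,\cdot\,;\RR)$, so it has a primitive which vanishes there. Moser's theorem
now gives a symplectomorphism $X_1\to X$ fixing the small ellipsoids.
\end{proof}

\section{Holomorphic curves and inflation}\label{sec:curves}

\subsection{Existence of curves}

We use the following consequence of Taubes' theorem \cite{Tau} and the
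wall-crossing formula \cite{KM,LL}.

\begin{theorem}\label{thm:taubes}
Let $(Y,\Omega)$ be a closed symplectic 4-manifold with $b_1=0$ and $b^+=1$, and
let $c=c_1(Y)$. Suppose that $B\in H_2(Y;\ZZ)$ satisfies
\[
B\cdot(B+c)\geq0,\qquad\Omega\cdot(B+c)>0.
\]
Let $\Omega'$ be deformation equivalent to $\Omega$, and let $J$ be
$\Omega'$-compatible. Then $B$ is a finite, possibly empty, sum of classes of
simple $J$-holomorphic curves. In particular $\Omega'\cdot B\geq0$.
\end{theorem}

Indeed, the second inequality forces the Seiberg--Witten invariant of $B$ to vanish
in one chamber. By the first inequality and wall-crossing, it is $\pm1$ in the
other. The latter is the chamber of Taubes' theorem, and it is unchanged by
deformation.

We also need two standard facts about an orthogonal configuration
$\bigcup C_i$ of symplectic spheres. For details in this setting, see \cite{MO}.
\begin{itemize}
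\item[(F1)] There is a compatible $J$ for which the $C_i$ are holomorphic and
every other simple $J$-curve of negative square is an embedded sphere of square
$-1$. To get it, perturb $J$ generically off the $C_i$. Then any other simple curve
$S$ of genus $g$ satisfies $c\cdot S+g-1\geq0$, and adjunction gives
$c\cdot S\leq S^2+2-2g$, with equality only if $S$ is embedded.
\item[(F2)] Finitely many simple $J$-curves other than the $C_i$ can be replaced by
homologous embedded symplectic surfaces which meet each other and the $C_i$
positively and orthogonally, without triple points. To do this, perturb to
positive double points \cite{McD91}, smooth the self-intersections, and apply
\cite[Lemma 2.3]{Gom}.
\end{itemize}

\subsection{Inflation}

The next lemma is a form of singular inflation, due to Li and Usher \cite{LU} and
McDuff and Opshtein \cite{MO}. We include the proof, since we use real
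coefficients.

\begin{lemma}\label{lma:inflation}
Let $\Sigma_l\subset(Y,\Omega)$ be finitely many closed connected embedded symplectic
surfaces, meeting orthogonally and without triple points. Let
$W=\sum_lm_l[\Sigma_l]$ with real $m_l\geq0$, and suppose that
$W\cdot\Sigma_l\geq0$ for all $l$. Then there is a piecewise smooth family of
symplectic forms $\Omega_s$, $s\geq0$, with $\Omega_0=\Omega$ and
$[\Omega_s]=[\Omega]+sW$, for which the $\Sigma_l$ remain symplectic and
orthogonal.
\end{lemma}

\begin{proof}
Near each crossing, choose a Darboux bidisc in which the two surfaces are the
coordinate discs. Extend these charts to tubular neighbourhoods, on which
\[
\Omega=\pi^*\Omega_l+d(u\,\theta),\qquad d\theta=-\pi^*(f_l\,\Omega_l).
\]
Here $\Omega_l=\Omega|_{\Sigma_l}$, the function $u\geq0$ is the area coordinate in
the fibre, and $\theta$ is a connection form which is the standard flat one near the
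crossings. The function $f_l$ vanishes near the crossings and satisfies
$\int f_l\Omega_l=\Sigma_l^2$. Subject to this, we are free to choose it, and we
arrange that $|f_l|\leq2|\Sigma_l^2|/(\Omega\cdot\Sigma_l)$.

Let $\chi(u)$ be non-increasing, equal to $1$ near $0$, and zero for
$u\geq\epsilon$, where $\epsilon$ is small. Then $\eta_l=-d(\chi\theta)$ extends to a
closed form dual to $\Sigma_l$. Put $\Omega_s=\Omega+s\sum_lm_l\eta_l$. Near
$\Sigma_l$ and away from the crossings,
\[
\Omega_s=\bigl(1-(u-sm_l\chi)f_l\bigr)\pi^*\Omega_l+(1-sm_l\chi')\,du\wedge\theta.
\]
Near a crossing, $\Omega_s$ is a sum of positive area forms on the two discs. So
$\Omega_s$ has the required properties as long as
$4sm_l|\Sigma_l^2|\leq\Omega\cdot\Sigma_l$ for all $l$.

This bound on $s$ depends only on the areas of the $\Sigma_l$. These do not
decrease, because $W\cdot\Sigma_l\geq0$. We can therefore repeat the construction
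indefinitely with steps of a fixed length.
\end{proof}

\section{Ellipsoids in rational surfaces}\label{sec:proofs}

\subsection{Proof of the Packing Theorem (Theorem \ref{thm:packing})}

We begin with the obstructions.

\begin{lemma}\label{lma:obstruction}
Suppose that condition {\rm(i)} of Theorem~\ref{thm:packing} holds; we do not assume
\eqref{eq:perimeter}. Choose any subdivisions, and let $W$ be the class associated
with the vectors $\lambda^{\alpha_j,\beta_j}$. If $B\in H_2(Y;\ZZ)$ satisfies
\[
B\cdot(B+c)\geq0,\qquad\omega\cdot B+c_1\cdot\omega>0,
\]
then $W\cdot B\geq0$.
\end{lemma}

\begin{proof}
Fix Delzant vectors $\lambda'$ and a number $t\in(0,1)$. For small $\epsilon>0$, the
vectors $\lambda=t\lambda^{\alpha_j,\beta_j}+\epsilon\lambda'$ are Delzant, and their
offcuts lie in $E(t'\alpha_j,t'\beta_j)$ for some $t'<1$. So we can form the blow-ups
$\Omega_{u\lambda}$ for $u\in(0,1]$. As $u\to0$, the number
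$W_{u\lambda}\cdot(B+c)$ tends to $\omega\cdot B+c_1\cdot\omega>0$. By
Theorem~\ref{thm:taubes}, $W_\lambda\cdot B\geq0$. Let $\epsilon\to0$ and $t\to1$.
\end{proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
The first inequality in (ii) is the volume constraint. Given a solution, write each
non-zero pair as $(x_j,y_j)=s_j\rho^{(j)}$, with $s_j\geq1$ and $\rho^{(j)}$ primitive.
Choose subdivisions containing the $\rho^{(j)}$. By \eqref{eq:cong} and
Lemma~\ref{lma:homology}(b), there is an integral class $S$ which restricts to $R$,
has intersection number $s_j$ with the sphere of $\rho^{(j)}$, and has intersection
number zero with the other spheres. By Lemma~\ref{lma:homology} and
\eqref{eq:system},
\[
S^2=R^2-\sum_j\frac{x_jy_j}{n_j}=-1,\qquad
c\cdot S=c_1\cdot R+\sum_js_j-\sum_j\frac{x_j+y_j}{n_j}=1-k+\sum_js_j\geq1.
\]
Also $\omega\cdot S=\omega\cdot R>0$. So Lemma~\ref{lma:obstruction} applies, and gives
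\[
0\leq W\cdot S=\omega\cdot R-\sum_j\min\{\alpha_jx_j,\beta_jy_j\}.\qedhere
\]
\end{proof}

For the converse, assume \eqref{eq:perimeter} and (ii). These conditions persist when
the $\alpha_j,\beta_j$ are decreased. By approximation from below, we may therefore
assume that each $\alpha_j/\beta_j$ is rational and that the volume inequality is
strict. Choose subdivisions containing the girdle vectors, and let $W$ be as in
Lemma~\ref{lma:girdle}. Then
\[
W^2>0,\qquad W\cdot C_i\geq0,\qquad W\cdot\Delta\geq0.
\]
Let $\Omega=\Omega_{\lambda'}$ be a pavilion blow-up of the germs, so small that
$\Omega\cdot\Delta>0$. This is possible by Lemma~\ref{lma:homology}(d). Both $W$ and
$[\Omega]$ pair positively with $\omega$, so they lie in the same component of the
positive cone of $Y$. Choose $J$ as in (F1).

\begin{proposition}\label{prp:nef}
Every simple $J$-holomorphic curve $S$ satisfies $W\cdot S\geq0$.
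\end{proposition}

\begin{proof}
This is true for the $C_i$. Since $b^+(Y)=1$, it is also true if $S^2\geq0$, by the
light cone lemma. By (F1), a counterexample must be an embedded sphere of square $-1$
which is not one of the $C_i$. There are only finitely many classes of square $-1$
with bounded positive $\Omega$-area, because $[\Omega]^\perp$ is negative definite. So
if there is a counterexample, we can choose one, $S$, of least $\Omega$-area. By
positivity of intersections, $s_i=S\cdot C_i\geq0$ for all $i$.

Suppose first that $S$ has intersection number at most $1$ with each chain. Let $R$ be
its restriction to $V$. Let $(x_j,y_j)$ be the vector of the sphere which $S$ meets in
the $j$th chain, or zero if there is none. By Lemma~\ref{lma:homology}, the
conditions \eqref{eq:cong} hold, and the equations $S^2=-1$, $c\cdot S=1$ are exactly
\eqref{eq:system}. Moreover $\omega\cdot R=\Omega\cdot S+\sum_i\lambda_i's_i>0$. We
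have found a solution, and \eqref{eq:ineq} says that $W\cdot S\geq0$. This is a
contradiction.

Hence there is a chain whose total class $C=C_1+\dots+C_m$ has $S\cdot C\geq2$.
Consider
\[
B=S+C-c.
\]
By adjunction, $S^2-c\cdot S=C^2-c\cdot C=-2$. Therefore
\[
B\cdot(B+c)=2\,S\cdot C-4\geq0,\qquad\Omega\cdot(B+c)=\Omega\cdot(S+C)>0.
\]
By Theorem~\ref{thm:taubes}, $B$ is a sum of simple $J$-curves. The class $c-C$ is the
sum of $\Delta$ and the other chains, so it has positive $\Omega$-area. Thus
$\Omega\cdot B<\Omega\cdot S$. By the choice of $S$, none of the curves making up $B$ is
a counterexample, so $W\cdot B\geq0$. It follows that
\[
W\cdot S=W\cdot B+W\cdot(c-C)\geq W\cdot\Delta\geq0,
\]
which is again a contradiction.
\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(i)}]
Write $W$ as a positive real combination of integral classes in the forward positive
cone. Theorem~\ref{thm:taubes} applies to large multiples of these classes. So $W$ is a
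non-negative real combination of finitely many simple $J$-curves. Add all the $C_i$ to
this collection, with coefficient zero if necessary, and modify the other curves using
(F2). By Proposition~\ref{prp:nef}, we may apply Lemma~\ref{lma:inflation}.

The resulting forms $\Omega_s/(1+s)$ have class $W_{\lambda(s)}$, where
\[
\lambda(s)=\frac{\lambda'+s\lambda^{\alpha_j,\beta_j}}{1+s}
\]
on the $j$th chain. After a reparametrisation, the family is smooth. By
Lemma~\ref{lma:blowdown}, the germs extend to disjoint embeddings of the offcuts for
$\lambda(s)$. Each subdivision contains its girdle vector, so the $j$th offcut contains
$E(t\alpha_j,t\beta_j)$ for $t=s/(1+s)$. Since $s$ is arbitrary, this proves (i).
\end{proof}

\subsection{Proof of the Staircase Theorem (Theorem \ref{thm:stairs})}

We now use Notation~\ref{not:mono}. By a solution we mean one with $k=1$, so that
\begin{equation}\label{eq:one}
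R^2=\frac{xy}{n}-1,\qquad c_1\cdot R=\frac{x+y}{n}.
\end{equation}
As $\omega=c_1$, the condition $\omega\cdot R>0$ is automatic. A solution with ratio
$r=x/y$ violates \eqref{eq:ineq} exactly when
\begin{equation}\label{eq:violate}
n\alpha>1+\frac1r\qquad\text{and}\qquad n\beta>1+r.
\end{equation}
Let $\overline{\cA}$ be the set of $(\alpha,\beta)$ such that
$(t\alpha,t\beta)\in\cA$ for all $t\in(0,1)$. A point lies in $\cA$ if and only if its
multiple by some $t>1$ lies in $\overline{\cA}$.

\begin{lemma}\label{lma:discrete}
Every solution satisfies \eqref{eq:hodge}. Each compact subinterval of $(1/\tau,\tau)$
contains only finitely many points of $\cR$.
\end{lemma}

\begin{proof}
Since $b^+(X)=1$, we have $dR^2\leq(c_1\cdot R)^2$. Substituting \eqref{eq:one} gives
\eqref{eq:hodge}. The left-hand side of \eqref{eq:hodge} is
$y^2(r-1/\tau)(\tau-r)$. So $y$, and hence $x$, is bounded on each compact
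subinterval.
\end{proof}

\begin{lemma}\label{lma:twist}
Let $\bar a$ be the inverse of $a$ modulo $n$. Then $N$ is an integer and
$N-2\equiv a+\bar a\bmod n$. Moreover $\phi(\cR)=\cR$.
\end{lemma}

\begin{proof}
Choose any subdivision. We have $y_1=x_m=1$, so $x_1\equiv a$ and $y_m\equiv\bar a$. By
Lemma~\ref{lma:homology}(d), the number $(N-2-x_1-y_m)/n=\Delta^2$ is an integer. This
proves the first claim.

Let $D\in H_2(V,\partial V;\ZZ)$ be the restriction of $\Delta$. Its rational class is
$c_1$, and $\partial D=y_1+y_m\equiv1+\bar a$ by Lemma~\ref{lma:homology}(b). Define
\[
T(R,x,y)=(R',x',y')=\bigl(xD-R,\ (N-2)x-y,\ x\bigr).
\]
If $(R,x,y)$ satisfies \eqref{eq:cong}, then $y\equiv\bar ax$, and so
\[
\partial R'\equiv(1+\bar a)x-y\equiv y',\qquad x'\equiv(a+\bar a)x-y\equiv ay'.
\]
If it satisfies \eqref{eq:one}, then
\[
c_1\cdot R'=xd-\frac{x+y}n=\frac{x'+y'}n,\qquad
(R')^2=x^2d-\frac{2x(x+y)}n+\frac{xy}n-1=\frac{x'y'}n-1.
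\]
Similar calculations apply to the inverse map
$(R,x,y)\mapsto(yD-R,\,y,\,(N-2)y-x)$. Finally, $x'/y'=\phi(x/y)$, and $\phi$ is a
bijection of $(1/\tau,\tau)$. So $T$ and its inverse preserve the positivity of $x$ and
$y$ for ratios in this interval.
\end{proof}

So far, $\cR$ could be empty. The next lemma will exclude this.

\begin{lemma}\label{lma:full}
Let $(\alpha,\beta)\in\overline{\cA}$ be a rational point with $n\alpha\beta=d$ and
$\alpha+\beta<d$, and let $(x,y)$ be its girdle vector. Then
\[
d-\alpha-\beta=\frac{n\alpha}{y}.
\]
\end{lemma}

\begin{proof}
Take a subdivision containing the girdle vector, and let $C$ be the total class of the
chain. By Lemma~\ref{lma:girdle}, the rational class $W$ satisfies
\[
W^2=0,\qquad W\cdot\Delta=d-\alpha-\beta>0,\qquad W\cdot C=n\alpha/y>0.
\]
We work modulo torsion. Let $F$ be the primitive integral class which is a positive
multiple of $W$. Then $c\cdot F=F\cdot\Delta+F\cdot C$ is a sum of two positive
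integers. It is enough to show that $c\cdot F\leq2$, for then both are equal to $1$.

By unimodularity, there is an integral class $G$ with $F\cdot G=-1$. For $B=lF+G$, we
have
\[
B\cdot(B+c)=l\,(c\cdot F-2)+G\cdot(G+c).
\]
Also $\omega\cdot F>0$. If $c\cdot F>2$, then $B$ satisfies the hypotheses of
Lemma~\ref{lma:obstruction} for large $l$, so $F\cdot B\geq0$. But $F\cdot B=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stairs}{\rm(a)} and {\rm(b)}]
Let $Q=(0,\sigma)^2$ and $\sigma'=(1+1/\tau)/n$. Then $\sigma'<\sigma$,
$\sigma+\sigma'=d$ and $n\sigma\sigma'=d$. On $Q$ we have
$\alpha\beta>\sigma(\alpha+\beta-\sigma)$. Hence, on $Q$,
\begin{equation}\label{eq:inrange}
n\alpha\beta\leq d\quad\text{implies}\quad\alpha+\beta<d.
\end{equation}
For a point of $Q$, the inequalities \eqref{eq:violate} can only hold if
$1/\tau<r<\tau$. Let $\cO\subset Q$ be the set of points for which \eqref{eq:violate}
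fails for every $r\in\cR$. By \eqref{eq:inrange} and Theorem~\ref{thm:packing},
\[
\overline{\cA}\cap Q=\cO\cap\{n\alpha\beta\leq d\}.
\]

We claim that $n\alpha\beta\leq d$ holds on all of $\cO$. Suppose not. The set $\cO$ is
closed under decreasing $\alpha$ and $\beta$, so it contains a compact arc of the curve
$n\alpha\beta=d$. This arc lies in $\overline{\cA}$, and on it $d-\alpha-\beta$ is
bounded below by a positive constant. By Lemma~\ref{lma:full}, the girdle vectors of
its rational points have bounded $y$, and hence bounded $x=\beta y/\alpha$. This is
impossible, because the arc has infinitely many rational points, all with different
aspect ratios. The claim follows, and so $\overline{\cA}\cap Q=\cO$.

If $\cR$ were empty, then $\cO$ would be all of $Q$. This contradicts the claim, since
$n\sigma^2>d$. The map $\phi$ is increasing and satisfies $\phi(r)>r$ on
$(1/\tau,\tau)$, and each of its orbits tends to $1/\tau$ and $\tau$ at its two ends.
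Part (a) now follows from Lemmas~\ref{lma:discrete} and~\ref{lma:twist}.

Finally, fix $(\alpha,\beta)\in Q$. The inequality $n\alpha\leq1+1/r_i$ holds for $i$
in a non-empty initial segment of $\ZZ$. The inequality $n\beta\leq1+r_i$ holds for $i$
in a non-empty final segment. The point lies in $\cO$ exactly when these segments cover
$\ZZ$, that is, when the first contains some $i$ and the second contains $i+1$. Thus
\[
\overline{\cA}\cap Q=\bigcup_{i\in\ZZ}
\left(0,\frac{1+r_i^{-1}}n\right]\times\left(0,\frac{1+r_{i+1}}n\right],
\]
and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stairs}{\rm(c)}]
It suffices to show that, for the stated aspect ratios,
$(\alpha,\beta)\in\overline{\cA}$ if and only if $\alpha+\beta\leq d$.

Suppose that $\alpha+\beta\leq d$. The aspect ratio is at least $\tau$, so
$(\alpha+\beta)^2\geq N\alpha\beta$. This gives
\[
n\alpha\beta\leq d,\qquad\frac1\alpha+\frac1\beta\geq\frac N{\alpha+\beta}\geq n.
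\]
By the second inequality, every solution satisfies
\[
\min\{\alpha x,\beta y\}\leq\frac{x+y}{1/\alpha+1/\beta}\leq\frac{x+y}n.
\]
So $(\alpha,\beta)\in\overline{\cA}$ by Theorem~\ref{thm:packing}.

Conversely, let $(\alpha,\beta)\in\overline{\cA}$ with $1\leq\alpha/\beta\leq N-2$.
Choose $x_1\in\{1,\dots,n\}$ congruent to $a$, and put $y_m=N+n-2-x_1$. Then
$y_m\geq N-2$, and $y_m\equiv\bar a$ by Lemma~\ref{lma:twist}. So there is a subdivision
with $\rho_1=(x_1,1)$ and $\rho_m=(1,y_m)$. For this subdivision,
Lemma~\ref{lma:homology}(d) gives $\Delta^2=-1$, and therefore
\[
\Delta\cdot(\Delta+c)=2\Delta^2+\Delta\cdot\sum_iC_i=0.
\]
Since $\omega\cdot\Delta=d>0$, Lemma~\ref{lma:obstruction} applies to $\Delta$. It gives
\[
0\leq W\cdot\Delta=d-\min\{\alpha x_1,\beta\}-\min\{\alpha,\beta y_m\}=d-\alpha-\beta.
\]
If instead $1\leq\beta/\alpha\leq N-2$, choose $y_m\in\{1,\dots,n\}$ congruent to
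$\bar a$, put $x_1=N+n-2-y_m$, and argue in the same way.
\end{proof}

\end{document}
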